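\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\renewcommand{\P}{{\bf P}}
\renewcommand{\O}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\nf}{\mathrm{nf}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Hnf}{\mathcal H^{\nf}_{d,g}}
\newcommand{\sA}{\mathsf A}
\newcommand{\BB}{\mathsf B}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\fp}{\mathfrak p}
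\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title[Chow rings of Hurwitz spaces in degrees four and five]{On the Chow rings of the Hurwitz spaces of degree four and five covers of $\P^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational Chow ring of the Hurwitz space of degree $5$ covers of $\P^1$ is tautological in every genus and codimension, as is that of the space of non-factoring covers of degree $4$. We also find all the relations, for $g\ge18$ in degree $5$ and for $g\ge12$ in degree $4$.
\end{abstract}

\maketitle

\section{Introduction}

Patel and Vakil \cite{PV} proved that $\kappa_1$ generates the rational Chow ring of the Hurwitz space of triple covers of $\P^1$. Here we treat degrees $4$ and $5$. Let $\HH_{d,g}$ be the stack of degree $d$ covers $C\to\P^1$, with $C$ smooth and connected of genus $g\ge2$, modulo automorphisms of the target. The branching is arbitrary. Let $\Hnf$ be the open substack of covers that do not factor through an intermediate curve, so that $\HH^{\nf}_{5,g}=\HH_{5,g}$. The universal cover
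$$
\xymatrix@C-1.1pc{\mathcal C\ar[rr]^{\alpha}\ar[rd]_{\phi}&&\mathcal P\ar[ld]^{\pi}\\&\HH_{d,g}}
$$
gives classes $\psi=c_1(\omega_\phi)$ and $t=c_1(\omega_\pi)$. The classes $\phi_*(\psi^i\alpha^*t^j)$ generate the {\sl tautological ring}. Among them are $\kappa_i=\phi_*\psi^{i+1}$ and
$$
a=-\tfrac12\phi_*(\psi\,\alpha^*t),\qquad w=-\tfrac12\phi_*(\psi^2\alpha^*t),\qquad c=-\tfrac12\pi_*t^3 .
$$

\begin{maintheorem}\label{thm:A}
For $d=4,5$ and every $g$, the ring $A^*(\Hnf)$ is generated by $\kappa_1,a,w,c$. In particular, $A^*(\HH_{5,g})$ is tautological.
\end{maintheorem}

\begin{remark}
The factoring covers have to be excluded. Canning and Larson \cite{CL2} deduce from van Zelm's theorem on the bielliptic locus \cite{vZ} that $A^*(\HH_{4,12})$ is not tautological.
\end{remark}

To describe the relations, give $t,x,y$ degrees $1,1,2$. Let $I_d\subset\Q[t,x,y]$ be the homogeneous ideal of the points $(1,\ell,\sum1/m_i)$, where $(m_1,\dots,m_\ell)$ runs over the partitions of $d$. The substitution
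\begin{equation}\label{eq:subst}
x=a-(g-1)t,\qquad y=w-\tfrac12\kappa_1t,\qquad t^2=c
\end{equation}
turns each $\Phi\in I_d$ into $\Phi_0+\Phi_1t$. Let $R_{d,g}$ be the quotient of $\Q[\kappa_1,a,w,c]$ by all these {\sl coefficients} $\Phi_0,\Phi_1$. Its graded pieces have dimensions
\begin{equation}\label{eq:hilb}
1,2,4,3,2,1,1,1,\dots\quad(d=4),\qquad 1,2,5,6,7,4,3,2,2,2,\dots\quad(d=5).
\end{equation}

\begin{maintheorem}\label{thm:B}
Let $d=4$ or $5$.
\begin{enumerate}
\item For every $g$, the ring $A^*(\Hnf)$ is a quotient of $R_{d,g}$, and the two agree in degrees $i\le g/3$.
\item Suppose $g\ge6d-12$. Then $A^i(\Hnf)=0$ for $i>g/3$, unless $d=5$ and $3i=g+1$. In that case $A^i(\HH_{5,g})$ is the one-dimensional quotient of $R^i_{5,g}$ by the relation
$$25\,\kappa_1^i=27\,i(i-1)\,a\kappa_1^{i-1}.$$
\end{enumerate}
\end{maintheorem}

The closest earlier work is that of Canning and Larson \cite{CL1,CL2}. They found the relations for $d=3$. For $d=4$ and $d=5$ they proved that $A^i(\Hnf)$ is tautological, and computed it, in the respective ranges
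$$i<\tfrac{g+3}4-4,\qquad i<\tfrac{g+4}5-16 .$$
The numbers \eqref{eq:hilb} are theirs, and $R_{d,g}$ is another presentation of their stable ring. Divisor classes are treated in \cite{DP,CL3}, and certain strata in low genus in \cite{CL5}. Theorem \ref{thm:A} removes the restriction on the codimension. Theorem \ref{thm:B} shows that, for $g\ge 6d-12$, the stable range is exactly $i\le g/3$, and it determines the ring beyond that range.

Canning and Larson embed a large open part of $\HH_{d,g}$ in a vector bundle over a stack of vector bundles on $\P^1$. The strata left out need not have the expected codimension, an obstacle already noted in \cite{PV}. We do not compute the classes of these strata. Instead we show that every class comes from a class of the same codimension in arbitrarily large genus. There are three ingredients:
\begin{enumerate}
\item A smooth compactification of the space of covers of a fixed $\P^1$, in which branch points may collide. It is a space of quasimaps in the sense of \cite{CCK}; compare also \cite{Deo}.
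\item The Coulomb branch algebra of Braverman, Finkelberg and Nakajima \cite{BFN}, which acts on the Chow rings of these compactifications. Actions of this kind appear in \cite{HKW,GK,BT}.
\item Gabber's theorem on characteristic varieties \cite{Gab}. We use it to show that one operator, which lowers the genus and preserves codimension, is surjective.
\end{enumerate}
This operator is an algebraic analogue of pullback along the stabilization maps used to prove homological stability for Hurwitz spaces \cite{EVW,LL,Ma}. The relations in Theorem \ref{thm:B}(2) come from those of Faber--Zagier and Pixton.

\subsection{Outline of the paper}
Section \ref{sec:prelim} constructs the compactification and Section \ref{sec:coulomb} the operators. Section \ref{sec:gabber} proves the surjectivity, and Section \ref{sec:gen} deduces Theorem \ref{thm:A}. The two parts of Theorem \ref{thm:B} are proved in Sections \ref{sec:low} and \ref{sec:high}.

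\subsection{Notation and conventions}
The ground field is $\CC$, and $d$ is $4$ or $5$. Chow groups have rational coefficients, which we extend to $\CC$ in Sections \ref{sec:coulomb}--\ref{sec:low}. We fix a coordinate $z$ on $\P^1$, and $T\subset PGL_2$ is the torus fixing $0$ and $\infty$. The integers $n$ and $g$ are related by $n=g+d-1$; for the auxiliary spaces we allow $g<2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Covers as sections of vector bundles}
Let $(\dim E,\dim F)$ be $(3,2)$ if $d=4$ and $(4,5)$ if $d=5$. Let $G\subset GL(E)\times GL(F)$ be the subgroup on which $\det F=(\det E)^{d-3}$, and put
$$
V=\operatorname{Sym}^2E\otimes F^\vee\quad(d=4),\qquad V=E\otimes\wedge^2F\otimes\det E^\vee\quad(d=5).
$$
An element $v\in V$ is a pair of conics, or a skew $5\times5$ matrix of linear forms. The conics, or the $4\times4$ Pfaffians, cut out a scheme $D(v)\subset\P E^\vee$. By the structure theorems of Casnati and Ekedahl \cite{CE,Cas} (see \cite{CL1,LVW} for the stack versions), the open part of $[V/G]$ where $D(v)$ is finite is the stack of Gorenstein covers of degree $d$. Here $E^\vee$ is the structure sheaf of the cover modulo constants.

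The locus where $D(v)$ is \'etale is thus an open orbit $V^{\et}\cong G/S_d$. The representations $E$ and $F$ of $S_d$ are the irreducible ones with partitions $(d-1,1)$ and $(d-2,2)$. We have $\dim G=\dim V$, and $V^{\et}$ is the nonvanishing locus of the determinant $\disc(v)$ of the map $\mathfrak g\to V$, $X\mapsto Xv$. This determinant takes values in $\det V=(\det E)^2$.

\subsection{Splitting types}
The $G$-bundles on $\P^1$ are classified by dominant coweights $\lambda$, which we write as lists of the degrees of the summands of $E$ and $F$. Let $|\lambda|$ be the degree of $E$. Throughout, $\chi$ runs over the weights of $V$ and $\beta$ over the roots of $G$; note that $\sum\chi(\lambda)=2|\lambda|$. Let $Q_\lambda\subset G$ be the parabolic subgroup with roots $\beta(\lambda)\ge0$, and $L_\lambda$ its Levi subgroup. Let $V_\lambda\subset V$ be the sum of the weight spaces with $\chi(\lambda)\ge0$, and $V_\lambda^{\et}=V_\lambda\cap V^{\et}$. Put
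$$
\Delta(\lambda)=\tfrac12\sum_\chi|\chi(\lambda)|-\sum_{\beta>0}|\beta(\lambda)| .
$$

\begin{lemma}\label{lem:Delta}
The function $\Delta$ is positive on nonzero real coweights. If $\lambda\ne0$ is integral and $|\lambda|=0$, then $\Delta(\lambda)\ge2$.
\end{lemma}

\begin{proof}
Write the numbers $\chi(\lambda)$ as $p_i+q_j+q_k$, with $p_1\ge\dots\ge p_m$ and $q_1\ge\dots\ge q_{m+1}$. For $d=4$ we have $m=2$ and the $q_j$ are the entries of $\lambda$ on $E$. For $d=5$ we have $m=4$ and they are the entries on $F$. List the pairs $jk$ in the order
$$11,12,13,22,23,33\qquad\text{or}\qquad12,13,14,23,15,24,25,34,35,45 .$$
Give $p_i+q_j+q_k$ the sign $+$ if $jk$ is among the first $2(m+1-i)$ pairs, and $-$ otherwise. The signed sum equals
$$2\sum_{i<j}(p_i-p_j)+2\sum_{j<k}(q_j-q_k)+2(q_1-q_{m+1}),$$
so $\Delta(\lambda)\ge q_1-q_{m+1}$. If the $q_j$ all equal $q$, the triangle inequality gives $\Delta(\lambda)\ge2\sum|p_i+2q|$. Both claims follow, because integers with sum zero either all vanish or have range at least $2$.
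\end{proof}

The minuscule coweight
$$\nu=(1,0,0;1,0)\quad(d=4),\qquad\nu=(1,0,0,0;1,1,0,0,0)\quad(d=5)$$
will correspond to adding a node. It satisfies $|\nu|=\Delta(\nu)=1$, $-1\le\chi(\nu)\le2$ and $\dim V_\nu=\dim Q_\nu$.

\subsection{A compactification}
Let $\mathcal B_n$ be the stack of $G$-bundles $P$ on $\P^1$ with $\deg E=n$. Let $\X_n$ be the stack of pairs $(P,s)$ with $s\in H^0(V_P)$ and $\disc(s)\not\equiv0$. It is empty for $n<0$, and $\X_0=BS_d$. Let $\widetilde\X_n$ be the stack of triples $(P,s,\xi)$, where $(P,s)\in\X_n$ and $\xi$ is a reduction of $P|_\infty$ to $Q_\nu$ for which $s(\infty)$ lies in $V_\nu$.

We write $\Y_n$ for either $\X_n$ or $\widetilde\X_n$, put $\Y=\coprod\Y_n$, and let $\Y_\lambda$ be the stratum where $P$ has splitting type $\lambda$. A {\sl bundle class} on $\Y$ is a class pulled back from the stack of all $P$, respectively all $(P,\xi)$. Each $(P,s)$ defines an \'etale cover of the generic point of $\P^1$. The superscript $\nf$ denotes the locus where its monodromy group is primitive. This locus is open, since monodromy can only shrink under specialization.

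A {\sl modification of type $\mu$} of $P$ at $0$ is a bundle $P'$ obtained by splitting $P$ near $0$ and twisting the summands by the multiples of the point $0$ prescribed by $\mu$. These modifications form an orbit $\Gr_\mu$ in the affine Grassmannian, of dimension $\sum_{\beta>0}|\beta(\mu)|$. Let $\Hk_\mu$ be the stack of pairs of objects of $\Y$, identified away from $0$, whose bundles $P,P'$ are related in this way. It has projections $p,p'$ to $\Y$. By means of $p$ it is the zero locus, in a $\Gr_\mu$-bundle over $\Y$, of the section $s$ of the vector bundle with fibers $V_P/(V_P\cap V_{P'})$. The symmetric description holds for $p'$.

\begin{proposition}\label{prop:Y}
The stack $\Y_n$ is a smooth proper Deligne--Mumford stack of dimension $2n$, and $\Hk_\mu$ is smooth of the expected dimension. The ring $A^*_T(\Y_n)$ is a free module of finite rank over $A^*_T(\mathrm{pt})$.
\end{proposition}

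\begin{proof}
The tangent complex of $\X_n$ is $R\Gamma(\mathfrak g_P\to V_P)$. The map is injective with torsion cokernel of length $2n$, so there are neither obstructions nor infinitesimal automorphisms. For $\widetilde\X_n$ and $\Hk_\mu$ the two sheaves are replaced by the subsheaves of finite colength that respect $\xi$ and the modification, and the same argument applies.

The stratum $\X_\lambda$ is open in $[H^0(V_P)/\Aut P]$. It is nonempty exactly when $V_\lambda^{\et}$ is, and then
\begin{equation}\label{eq:dim}
\dim\X_\lambda=|\lambda|+\Delta(\lambda)+(\dim V_\lambda-\dim Q_\lambda).
\end{equation}
The last term is nonnegative, because stabilizers on $V^{\et}$ are finite. Hence $\Delta(\lambda)\le|\lambda|$, and $\X_n$ has finite type by Lemma \ref{lem:Delta}.

Consider an object over the fraction field of a discrete valuation ring $R$. By Abhyankar's lemma, after a finite extension of $R$ its $S_d$-torsor extends over the generic point of the special fiber of $\P^1_R$. Then $(P,s)$ is defined off finitely many closed points of a regular surface, so it extends across them. Isomorphisms extend uniquely in the same way. Thus $\X_n$ is proper. So is $\widetilde\X_n$, which is closed in a flag bundle over $\X_n$.

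Finally, $\Y_n$ has a finite stratification by open substacks of quotients of vector spaces by connected linear groups. For $\widetilde\X_n$, refine $\Y_\lambda$ by the orbits of $\Aut P$ on $G/Q_\nu$. Therefore $\Y_n$ has the Chow--K\"unneth generation property, which for a smooth proper Deligne--Mumford stack implies that the cycle class map is an isomorphism \cite[\S3]{CL4}. So $H^*(\Y_n)$ is even, and $H_T^*(\Y_n)$ is free of rank $\dim A^*(\Y_n)$. By Nakayama's lemma $A^*_T(\Y_n)$ has that many generators and surjects onto $H^*_T(\Y_n)$, so it is free.
\end{proof}

\subsection{Singular covers}
The next lemma is a geometric form of the maximality criteria for quartic and quintic rings \cite{Bh}.

\begin{lemma}\label{lem:sing}
A pair $(P,s)\in\X_n$ fails to define a smooth cover if and only if $s$ stays regular under a modification of type $-\nu$ at some point. Smooth, simply branched, possibly disconnected covers are dense in $\X_n$.
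\end{lemma}

\begin{proof}
The modification exists at a point when, in some local frame, each coordinate $s_\chi$ vanishes there to order at least $\chi(\nu)$. We claim that this happens exactly when $D(s)$ has a point in that fiber with tangent space of dimension at least $2$.

For $d=4$ the condition says that one conic vanishes at a point of $\P E^\vee$ and the other vanishes there to second order, so the claim is clear. For $d=5$ it says that, at a point of $\P E^\vee$, the skew form has a plane $\langle e_1,e_2\rangle$ in its kernel $K$ and $ds(e_1,e_2)=0$. If the form has rank $2$, the conormal space of $D(s)$ is the image of $ds$ on $\wedge^2K$. Every element of this three-dimensional space is decomposable, which gives the claim. If the form is zero, the Pfaffians vanish to second order, and the four linear conditions $ds(e_1,e_2)=0$ have a solution in the Grassmannian $G(2,5)$.

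If there is no such point, $D(s)$ is a smooth curve. Its Koszul or Buchsbaum--Eisenbud resolution shows that the pushforward of $\O_{D(s)}$ to $\P^1$ is locally free. So no component is vertical, and $D(s)$ is a cover.

By Proposition \ref{prop:Y}, the modifications of type $-\nu$ at a varying point form a stack of dimension $2n-1$. Smooth covers are therefore dense, and any smooth cover deforms to a simply branched one.
\end{proof}

In particular, $\Hnf$ is open in $[\X^{\nf}_n/PGL_2]$.

\section{The Coulomb branch: Hecke operators on Chow rings}\label{sec:coulomb}

\subsection{The algebra and its action}
Write $A_T^*(\mathrm{pt})=\CC[t]$, with $t$ the class of the cotangent line at $0$. Let $\mathcal S$ be the stack of all pairs $(P,s)$ on the formal disc at $0$, modulo $T$. Let $\mathcal R\rightrightarrows\mathcal S$ be the groupoid of isomorphisms over the punctured disc. It is the union of closed substacks $\mathcal R_{\le\mu}$, on which the type of the modification is bounded. Under the first projection, each is projective over $\mathcal S$ and is pulled back from a smooth stack of finite jets.

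Let $\sA_t$ be the direct limit of their Chow groups. By smoothness these are bivariant groups over $\mathcal S$ \cite[Ch.~17]{Ful}. The bivariant product, followed by pushforward along composition, makes $\sA_t$ a $\CC[t]$-algebra. The stratum $\mathcal R_\mu$ is a vector bundle over the classifying stack of a group with reductive part $L_\mu\times T$. So Chow groups agree here with Borel--Moore homology, and $\sA_t$ is spanned by lifts of classes $\gamma\in A^*_{L_\mu\times T}(\mathrm{pt})$ for dominant $\mu$. We write $m_\mu$ for the class of the closure of $\mathcal R_\mu$.

Up to the order of multiplication, $\sA_t$ is the quantized Coulomb branch algebra of $(G,V)$. (For either description of the product, restriction to $s=0$ is the injective homomorphism $\mathbf z^*$ of \cite[\S5]{BFN}.)

\begin{theorem}[Braverman--Finkelberg--Nakajima {\cite[\S\S3, 5, 6]{BFN}}]
The algebra $\sA_t$ is flat over $\CC[t]$, and $\sA=\sA_t/(t)$ is commutative and finitely generated.
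\end{theorem}

Thus $\sA$ has the Poisson bracket $\{m,m'\}=t^{-1}[m,m']\bmod t$.

Pulling $\mathcal R$ back to $[\Y/T]$ along either projection gives the stack of modifications at $0$ of objects of $\Y$. By the bivariant base change and projection formulas,
$$m(\zeta)=p_*(p'^*\zeta\cdot m)$$
defines an action of $\sA_t$ on $\bigoplus A^*_T(\Y_n)$. The action commutes with restriction to any $T$-invariant open substack that is stable under modifications at $0$, such as $\Y^{\nf}$.

Taking $s=0$ gives an action on the Chow rings of the stacks of bundles, and pullback to $\Y$ is $\sA_t$-linear. Indeed, to act on a bundle class we may first push $m$ forward to the stack on which $s$ is not required to be regular in $V_{P'}$. That stack is a vector bundle over the stack of pairs $(P,P')$, so the resulting class is a pullback from the latter. In particular, $\sA_t$ preserves bundle classes.

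A lift of $\gamma\in A^j_{L_\mu\times T}(\mathrm{pt})$ lowers $n$ by $|\mu|$ and raises codimension by $j+\Delta(\mu)-|\mu|$. We say that it has {\sl degree} $|\mu|$ and {\sl weight} $j+\Delta(\mu)$. These are gradings of $\sA_t$, and the Poisson bracket lowers weight by one. By Lemma \ref{lem:Delta}, each weight space is finite-dimensional. By the same lemma, the part of degree zero and weight one is spanned by $t$ and $h=c_1(E|_0)$.

\subsection{The operators $\ee$ and $\ff$}
Put $\ff=m_\nu$ and $\ee=m_{-\nu}$. Both have weight one, and $\ff$ preserves codimension.

\begin{proposition}\label{prop:sl2}
There is a constant $\epsilon\ne0$ with
$$[\ff,\ee]=\epsilon\,t\left(h-\tfrac14(\dim V)\,t\right).$$
The constant $\ff(1)$ is nonzero, and $\{h,m\}=\deg(m)\,m$ for homogeneous $m\in\sA$.
\end{proposition}

\begin{proof}
Let $u$ be the vector of Chern roots of $P|_0$. Twisting by $\mu$ replaces $u$ by $u-t\mu$, which gives the last claim. By localization, $\ff$ sends an invariant polynomial $\zeta(u)$ to $\sum_\mu A_\mu(u)\zeta(u-t\mu)$, where $\mu$ runs over the Weyl orbit of $\nu$ and
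$$
A_\mu(u)=\frac{\prod_\chi\prod_{0\le j<-\chi(\mu)}(\chi(u)+jt)}{\prod_{\beta(\mu)=-1}\beta(u)} .
$$
The same formula with $-\nu$ describes $\ee$. For reasons of degree and weight, $[\ff,\ee]$ is $t$ times a linear combination of $h$ and $t$. So it equals the term without shift in the commutator of the two difference operators. That term is
$$
\sum_\mu\left(S_\mu(u-\tfrac t2\mu)-S_\mu(u+\tfrac t2\mu)\right),\qquad S_\mu(u)=A_\mu(u+\tfrac t2\mu)\,A_{-\mu}(u-\tfrac t2\mu).
$$
Translate $u$ in the central direction to get $\bar u$ with $\chi(\bar u)=\chi(u)-t/2$ for all $\chi$. As a function of $\bar u$ and $t$, each $S_\mu$ is even in $t$. So the sum is odd in $t$. Since $h(\bar u)=h-\frac14(\dim V)t$, this proves the formula for some $\epsilon$.

To see that $\epsilon\ne0$, apply the commutator to $1\in A^*_T(\X_0)=\CC[t]$. Here $\ee\ff(1)=0$, as $\X_{-1}$ is empty. The correspondence $\Hk_\nu$ between $\X_0$ and $\X_1$ is $[V^{\et}_\nu/Q_\nu]$, which has at most one point. By Lemma \ref{lem:sing} it has one, whose image in $\X_1$ is the trivial cover with two sheets glued over $0$. Near this point $\X_1$ has local coordinates $b_1,b_2$, given by the double covers $v^2=z^2+b_1z+b_2$, and $T$ acts on both with nonzero weight. Now $\ff\ee(1)$ is a positive multiple of the self-intersection of this point, so it is nonzero. Likewise $\ff(1)$ is the degree of the correspondence over $\X_0$, which is positive.
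\end{proof}

\subsection{The stratification by splitting type}
Order coweights lexicographically. This order is compatible with addition, and in each degree it refines dominance. Let $F^{\ge\lambda}$ and $F^{>\lambda}$ be the subgroups of $A^*(\Y_{|\lambda|})$ supported on the corresponding closed unions of strata. Their quotient $\gr^\lambda$ is a quotient of $A_*(\Y_\lambda)$.

For dominant $\lambda$, let $\sigma(\lambda)$ be the cone of dominant $\mu$ such that $\chi(\mu)\ge0$ whenever $\chi(\lambda)\ge0$, and $\chi(\mu)\le0$ whenever $\chi(\lambda)<0$. There are finitely many such cones. We have $\lambda\in\sigma(\lambda)$, and $V_{\lambda+\mu}=V_\lambda$ for $\mu\in\sigma(\lambda)$. Each cone has full dimension. To find an interior point, move $\lambda$ slightly in the positive central direction, and then much less in a regular dominant direction.

\begin{lemma}\label{lem:strata}
For integral $\mu\in\sigma(\lambda)$, the operator $m_\mu$ maps $F^{\ge\lambda+\mu}$ to $F^{\ge\lambda}$ and $F^{>\lambda+\mu}$ to $F^{>\lambda}$. The induced map $\gr^{\lambda+\mu}\to\gr^\lambda$ is surjective.
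\end{lemma}

\begin{proof}
If $P$ has type $\lambda'$ and $P'$ is a modification of type $\mu'$, then the type of $P'$ is dominated by $\lambda'+\mu'$. This follows by comparing the degrees of subbundles, and it proves the first claim. It also shows that the induced map involves only the pairs $(P,P')$ of types $(\lambda,\lambda+\mu)$. For these the modification has type exactly $\mu$, so by Proposition \ref{prop:Y} the map is Gysin pullback along $p'\colon\Hk_\mu\to\Y$, followed by $p_*$.

Let $\W$ be the stack of such pairs of bundles. It is open in $[\Gr_{-\mu}/\Aut P']$, so it is smooth and irreducible. The group $\Aut P$ is connected of dimension $\dim Q_\lambda+\sum_{\beta>0}\beta(\lambda)$, and similarly for $P'$. Hence the fiber of $\W\to B\Aut P$ is irreducible of dimension $\dim Q_\lambda/Q_{\lambda+\mu}$. It contains the {\sl split} modification, obtained by twisting a global splitting of $P$. The $L_\lambda$-orbit of that modification is the complete variety $Q_\lambda/Q_{\lambda+\mu}$, so this orbit is the whole fiber. Thus every pair in $\W$ is split. The automorphism group of a pair contains the Levi subgroup $L_{\lambda+\mu}$ of $\Aut P'$, so $\W\to B\Aut P'$ is a bundle of affine spaces.

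For a split pair, the hypothesis on $\mu$ gives $H^0(V_P)\subset H^0(V_{P'})$. So the part $Z$ of $\Hk_\mu$ lying over $\W$ is a flag bundle over $\Y_\lambda$, and $p_*\colon A_*(Z)\to A_*(\Y_\lambda)$ is surjective.

It remains to see that the pullback $A_*(\Y_{\lambda+\mu})\to A_*(Z)$ is surjective. We may first pull back along $\W\to B\Aut P'$, and we may drop the open condition $\disc\not\equiv0$. Evaluation at $\infty$ maps both $H^0(V_P)$ and $H^0(V_{P'})$ onto $V_\lambda$. Both stacks are therefore affine bundles over the stack that records only the pair of bundles, $s(\infty)$ and, if present, $\xi$. One is a subbundle of the other, of codimension $\sum_\chi\max(\chi(\mu),0)$. This is the rank of the bundle $V_{P'}/(V_P\cap V_{P'})$ that cuts it out, so the Gysin map is an isomorphism.
\end{proof}

\section{Gabber's theorem: lowering the genus}\label{sec:gabber}

We use the following case of \cite[Thm.~II]{Gab}.

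\begin{theorem}[Gabber]
Let $N_t$ be a finitely generated left or right $\sA_t$-module without $t$-torsion. Every minimal prime of the support of the $\sA$-module $N_t/tN_t$ is closed under the Poisson bracket.
\end{theorem}

The main result of this section is:

\begin{theorem}\label{thm:surj}
The map $\ff\colon A^i(\Y_{n+1})\to A^i(\Y_n)$ is surjective for all $i$ and $n$.
\end{theorem}

To obtain a finitely generated module, we bound the branching at $\infty$. Fix $k$, and let $\Y^k\subset\Y$ be the open substack where $\disc(s)$ vanishes to order at most $k$ at $\infty$. It is stable under modifications at $0$. Put
$$
N_t=\bigoplus_n\operatorname{Hom}_{\CC[t]}\bigl(A^*_T(\Y^k_n),\CC[t]\bigr),\qquad N=N_t/tN_t=\bigoplus_nN_n .
$$
Then $N_t$ is a bigraded right $\sA_t$-module without $t$-torsion, and $N_n$ is dual to a quotient of $A^*(\Y^k_n)$. Dualizing the filtration by splitting type gives an increasing filtration of $N$. By Lemma \ref{lem:strata},
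\begin{equation}\label{eq:inj}
m_\mu\colon\gr_\lambda N\to\gr_{\lambda+\mu}N\quad\text{is injective for integral }\mu\in\sigma(\lambda).
\end{equation}

\begin{lemma}\label{lem:pure}
The $\sA$-module $N$ is finitely generated, and $\dim\sA/\fp=\rk G$ for each of its associated primes $\fp$.
\end{lemma}

\begin{proof}
First, $\dim\gr_\lambda N$ is bounded independently of $\lambda$. Indeed, $A_*(\Y^k_\lambda)$ is unchanged if we replace $\Aut P$ by $L_\lambda$ and $H^0(V_P)$ by its image in the $k$-jets at $\infty$. Only finitely many groups and images occur, and each $A_*(\Y_\lambda^k)$ is finite-dimensional.

Fix a cone $\sigma$ and an integer $r$. By \eqref{eq:inj}, the set of $\lambda$ with $\sigma(\lambda)=\sigma$ and $\dim\gr_\lambda N\ge r$ is an ideal in the finitely generated monoid of lattice points of $\sigma$. So it has finitely many generators $\lambda_0$. If $\dim\gr_\lambda N=r$ and $\lambda=\lambda_0+\mu$, the injection $\gr_{\lambda_0}N\to\gr_\lambda N$ is bijective. Only finitely many pairs $(\sigma,r)$ occur, so $N$ is finitely generated.

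An associated prime $\fp$ is the annihilator of a nonzero bihomogeneous element $\eta$. Nonempty strata satisfy $\Delta(\lambda)\le|\lambda|$, so $\sum_{j\le n}\dim N_j=O(n^{\rk G})$. If the leading term of $\eta$ lies in $\gr_\lambda N$, then the elements $\eta m_\mu$ with $\mu\in\sigma(\lambda)$ are linearly independent by \eqref{eq:inj}. Hence $\sA/\fp\cong\eta\sA$ has growth of order exactly $n^{\rk G}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surj}]
By Lemma \ref{lem:pure} and the graded Nakayama lemma, $N_t$ is finitely generated, and every associated prime $\fp$ of $N$ is minimal. So $\fp$ is closed under the Poisson bracket. Elements of negative degree act locally nilpotently on $N$, and therefore lie in $\fp$. In particular $\ee\in\fp$.

Suppose that $\ff\in\fp$ as well. Then $\{\ee,\cdot\}$ and $\{\ff,\cdot\}$ act on each weight space of $\sA/\fp$. These spaces are finite-dimensional, so the commutator of the two operators has trace zero. By Proposition \ref{prop:sl2}, this commutator is $\epsilon$ times the degree operator, whose eigenvalues on $\sA/\fp$ are nonnegative. So $\sA/\fp$ lies in degree zero. It then embeds in a single $N_n$ and is finite-dimensional, contrary to Lemma \ref{lem:pure}.

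Thus $\ff$ lies in no associated prime, and it is injective on $N$. Take $k\ge2n+2$. By the freeness in Proposition \ref{prop:Y}, the spaces $N_n$ and $N_{n+1}$ are then the full duals of $A^*(\Y_n)$ and $A^*(\Y_{n+1})$.
\end{proof}

\section{Generators of the Chow ring of $\Hnf$}\label{sec:gen}

\subsection{Large genus}
The following is a qualitative version of the codimension estimates in \cite{CL1}, valid also for singular covers.

\begin{lemma}\label{lem:stable}
The codimension in $\Y^{\nf}_n$ of the locus where $V_P$ is not globally generated tends to infinity with $n$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of real dominant $\mu$ such that some $\chi(\mu)\le0$ and $V^{\et}_\mu$ has a $\CC(z)$-point with primitive monodromy. It contains the splitting types in question. It is a finite union of closed, pointed, rational polyhedral cones, on each of which $|\mu|-\Delta(\mu)$ is linear. By \eqref{eq:dim}, the codimension of $\Y_\lambda$ is at least $|\lambda|-\Delta(\lambda)-O(1)$. So it suffices to prove $\Delta(\mu)<|\mu|$ for integral $\mu\ne0$ in $\Sigma$. Note that such a $\mu$ is not central.

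Suppose the inequality fails. By \eqref{eq:dim}, the stratum $\X_\mu$ is open in $\X_{|\mu|}$, we have $|\mu|=\Delta(\mu)>0$, and $\dim V_\mu=\dim Q_\mu$. The last equality gives $V^{\et}_\mu=Q_\mu/H$ for a subgroup $H\subset S_d$. Every $\CC(z)$-point of $V_\mu^{\et}$ then has monodromy conjugate into $H$, so $H$ is primitive. By Lemma \ref{lem:sing}, $\X_\mu$ contains a simply branched cover, so $H$ contains a transposition. Hence $H=S_d$. But $S_d$ lies in no proper parabolic subgroup of $G$, since it acts irreducibly on $E$ and $F$.
\end{proof}

\begin{theorem}\label{thm:bundle}
Every class in $A^*_T(\Y^{\nf}_n)$ is a bundle class.
\end{theorem}

\begin{proof}
By Nakayama's lemma it suffices to treat $A^i(\Y_n^{\nf})$. Where $V_P$ is globally generated, $\Y$ is open in a vector bundle over an open part of the stack of bundles. By Lemma \ref{lem:stable} and excision, $A^i(\Y^{\nf}_{n+j})$ therefore consists of bundle classes for $j\gg0$. By Theorem \ref{thm:surj} and restriction, $\ff^j$ maps this group onto $A^i(\Y_n^{\nf})$, and $\ff$ preserves bundle classes.
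\end{proof}

\subsection{The ring of bundle classes}
For a stack with an action of $PGL_2$, restriction to $0$ identifies the Chow ring of the universal $\P^1$ over the quotient with the $T$-equivariant Chow ring. This matches our two uses of $t$. The $PGL_2$-equivariant ring is the fixed ring of the involution $\iota$ that exchanges $0$ and $\infty$. We have
$$\iota t=-t,\qquad t^2=c,\qquad\pi_*\zeta=(\iota\zeta-\zeta)/t,$$
and each class is uniquely $\zeta_0+\zeta_1t$ with $\iota$-invariant coefficients.

Put $\BB_n=A^*_T(\mathcal B_n)$. By Larson's theorem \cite{Lar} (see also \cite{CL1}), $\BB_n^\iota$ is freely generated by $c$ and the coefficients of the basic characteristic classes of $G$, apart from the constant $\pi_*c_1(E)=n$. Equivalently,
$$
\BB_n=\Lambda[\theta],\qquad\theta_j^E=\pi_*\ch_{j+1}E\quad(1\le j<\rk E),\qquad\theta^F_j=\pi_*\ch_{j+1}F\quad(1\le j<\rk F),
$$
where $\Lambda$ is the polynomial ring in $t$ and the characteristic classes of $P|_\infty$. Define
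$$K_g=\ker\bigl(\BB_n\to A^*_T(\X^{\nf}_n)\bigr).$$
The sum of the $K_g$ is stable under $\sA_t$ and $\pi_*$.

\subsection{Removing the singular covers}
The condition in Lemma \ref{lem:sing} depends only on the first jet of $s$. Let $S$ be the Chow ring of the stack of smooth jets, which is open in
$$\bigl[V(\CC[z]/z^2)\big/\bigl(G(\CC[z]/z^2)\rtimes T\bigr)\bigr].$$
Thus $S=A^*_{G\times T}(\mathrm{pt})/\mathcal I$ for an ideal $\mathcal I$. Since $\psi=c_1(\omega_\alpha)+t$, the classes $k_j=\alpha_*\psi^j$ are defined in $S$. We compute $S$ by restricting to local models, as in the theory of Thom polynomials; compare \cite{KL}.

\begin{lemma}\label{lem:jets}
The assignment $x=k_1$, $y=k_2$ identifies $S$ with $\Q[t,x,y]/I_d$. A basis over $\Q[t]$ consists of the $x^j$ with $0\le j<d$ and the $yx^j$ with $0\le j<d-3$.
\end{lemma}

\begin{proof}
There is one orbit of smooth jets for each partition of $d$, represented by $\coprod\{z=v^{m_i}\}$. Its codimension is the dimension $d-\ell$ of the automorphism group of the fiber. The automorphism group of the cover of $\operatorname{Spec}\CC[z]/z^2$ contains no torus, so the orbit has Chow ring $\Q[t]$. Hence $S$ is spanned over $\Q[t]$ by classes of degrees $0,1,2,2,3$ for $d=4$, and $0,1,2,2,3,3,4$ for $d=5$.

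On the orbit of a partition, $k_j$ restricts to $t^j\sum m_i^{1-j}$. There are two partitions of each length $2,\dots,d-2$, which $k_2$ separates, and one of each other length. So the listed monomials have independent restrictions to the orbits. Their degrees are those just found. By counting dimensions they form a basis, and restriction to the orbits is injective.
\end{proof}

\begin{proposition}\label{prop:present}
There is a surjection $\BB_n^\iota\to R_{d,g}$, and $A^*(\Hnf)$ is the quotient of $R_{d,g}$ by the image of $K_g^\iota$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:bundle}, $A^*_{PGL_2}(\X_n^{\nf})=\BB_n^\iota/K_g^\iota$. By Lemma \ref{lem:sing}, the classes supported off $\Hnf$ are the classes $\pi_*p_*\zeta$, where $\zeta$ is a $T$-equivariant class on the part of $\Hk_{-\nu}$ over $\X_n^{\nf}$. After exchanging $0$ and $\infty$, this stack is $\widetilde\X^{\nf}_{n-1}$, because $\chi(\nu)\ge-1$ for all $\chi$. By Theorem \ref{thm:bundle} again, $\zeta$ comes from the $\Gr_{-\nu}$-bundle over $\mathcal B_n$.

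So $p_*\zeta$ is the pushforward from this flag bundle of $\zeta$ times the Euler class of $V_P/(V_P\cap V_{P'})$. The same formula produces the ideal $\mathcal I$, since the singular jets are the image of the corresponding subbundle of the bundle of jets on $\Gr_{-\nu}$. The classes $p_*\zeta$ therefore span the image of $\mathcal I\BB_n$.

Now $J=\pi_*(\mathcal I\BB_n)$ is the ideal generated by the coefficients of the elements of $\mathcal I$. By the freeness of $\BB_n^\iota$, the quotient $\BB_n^\iota/J$ is the universal graded $\Q[c]$-algebra $R$ with a graded $\Q[t]$-algebra map $S\to R[t]/(t^2-c)$ such that $\pi_*k_1=2g-2$. By Lemma \ref{lem:jets} and \eqref{eq:subst}, this algebra is $R_{d,g}$.
\end{proof}

Theorem \ref{thm:A} follows at once from Proposition \ref{prop:present}.

\section{The Chow ring in codimension at most $g/3$}\label{sec:low}

In this section we prove the following proposition. With Proposition \ref{prop:present}, its first part gives Theorem \ref{thm:B}(1).

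\begin{proposition}\label{prop:K}
\begin{enumerate}
\item If $3i\le g$, then $K^i_g=0$.
\item If $d=5$ and $r\ge1$, then $\dim K^r_{3r-1}\le1$.
\end{enumerate}
\end{proposition}

We construct operators that differentiate a relation, at a cost of at most three in genus for each unit of codimension. This is analogous to Miller's use of products of homology classes to detect polynomials in the $\kappa_i$ \cite{Mil}.

\subsection{Operators from modifications of the trivial cover}
Let $\Sp$ be the space of modifications at $0$ of the trivial cover. It is closed in the affine Grassmannian, and projective in each degree.

\begin{lemma}\label{lem:ops}
For each generator $\theta_j^E$ or $\theta_j^F$ there is an element of $\sA_t$ that lowers codimension by $j$, of degree $3$ if $j=1$ and of degree less than $3j$ otherwise. These can be chosen so that every element of $\BB_n$ killed by all of them lies in $\Lambda$.
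\end{lemma}

\begin{proof}
The variety $\Sp\cap\Gr_\mu$ is smooth, and $T$ contracts it to its fixed locus. By Bia\l ynicki-Birula's theorem it is an affine bundle over that locus. The quotient of the fixed locus by $S_d$ is $[V_\mu^{\et}/Q_\mu]$, whose Chow ring is a quotient of $A^*_{L_\mu}(\mathrm{pt})$. By excision, $m\mapsto m\cap[\X_0]$ maps $\sA$ onto $A_*([\Sp/S_d])$. So for each complete $j$-dimensional subvariety $Z\subset\Sp$ there is a homogeneous $m_Z\in\sA_t$ with $m_Z(\theta^I)=\int_Z\theta^I$ for all monomials $\theta^I$ of degree $j$. The degree of $m_Z$ is the degree of the modifications in $Z$.

By Grothendieck--Riemann--Roch, a modification changes each $\theta$ by a class that depends only on data on the disc at $0$. The operator $m_Z$ is $\Lambda$-linear, so Taylor's formula gives
$$m_Z=\sum_Ib_I\,\partial_\theta^I/I!,$$
where $b_I$ is a polynomial of degree $\deg\theta^I-j$ in $t$ and the characteristic classes of $P|_0$. Filter $\BB_n$ by degree in the $\theta$. Since $\ch_{i+1}|_0=\ch_{i+1}|_\infty-t\theta_i$, a coefficient $b_I$ of positive degree has filtration smaller than its degree. So on leading terms $m_Z$ acts as
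$$\partial_Z=\sum_{\deg\theta^I=j}\Bigl(\int_Z\theta^I\Bigr)\partial_\theta^I/I! .$$

It now suffices to find, for each generator, a subvariety $Z$ of the stated degree on which it has nonzero integral. For $\theta_j^F$ we also require the modified bundle $E$ to be constant on $Z$. The linear parts of the $\partial_Z$ are then triangular, so the $\partial_Z$ generate all constant coefficient operators in the $\theta$.

{\sl The class $\theta_1^E$.} Glue three sheets of the trivial cover into the planar triple point $v(v-z)(v-\tau z)=0$. These modifications have degree $3$, and the lattice $E$ varies with $\tau$. Let $Z$ be the closure of this family. The integral is nonzero, because $\theta_1^E$ is ample up to sign on the affine Grassmannian of $GL(E)$.

{\sl The class $\theta^F_1$.} For $d=4$ take $Z=\Gr_\mu=\P^1$ with $\mu=(1,1,1;2,1)$; here $V_\mu=V$. For $d=5$ take $\mu=(1,1,1,0;2,1,1,1,1)$. A point of $\Sp\cap\Gr_\mu$ is a point of $\P E^\vee$ together with a hyperplane isotropic for the skew form at that point. Fix one of the five forms of rank $2$, and let $Z$ be the line of hyperplanes containing its kernel. In both cases the degree is $3$.

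{\sl The classes $\theta_j^E$ with $j\ge2$, and $\theta_3^F,\theta^F_4$.} For the former take $\mu=(2,1,1;2,2)$ or $(2,1,1,1;2,2,2,2,2)$, of degree $d<6$. For the latter take $\mu=(2,2,2,2;4,3,3,3,3)$, of degree $8<9$. In each case $V_\mu=V$, so $\Sp$ contains the projective space $\Gr_\mu$. The class in question restricts to $\ch_j\O(-1)$, and we let $Z$ be a linear subspace.

{\sl The class $\theta_2^F$, for $d=5$.} Take $\mu=(1,1,1,1;2,2,2,1,1)$, of degree $4$. Then $Z=\Sp\cap\Gr_\mu$ is the surface cut from $G(2,5)$ by four hyperplanes. The two Schubert classes of codimension two have degrees $3$ and $2$ on $Z$, so $\int_Z\theta^F_2=\pm\frac12$.
\end{proof}

\begin{lemma}\label{lem:killed}
A homogeneous $\rho\in\BB_n$ that is killed by $\pi_*$, by $\pi_*\ff$ and by the operators of Lemma \ref{lem:ops} is a multiple of an even power of $t$.
\end{lemma}

\begin{proof}
We have $\rho\in\Lambda$ and $\iota\rho=\rho$. The involution sends $\ch_{j+1}|_\infty$ to $\ch_{j+1}|_\infty-t\theta_j$, and the $\theta$ are algebraically independent over $\Lambda$. So $\rho$ is a polynomial in $t$ and $h'=c_1(E|_\infty)$, invariant under $(t,h')\mapsto(-t,h'-nt)$. Up to the nonzero factor $\ff(1)$, the class $\ff\rho\in\BB_{n-1}$ is the same polynomial. So that polynomial is also invariant under $(t,h')\mapsto(-t,h'-(n-1)t)$. It is thus invariant under $h'\mapsto h'+t$, and depends only on $t^2$.
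\end{proof}

\subsection{Powers of $t$}

\begin{lemma}\label{lem:t}
We have $t^{2k}\notin K_g$ if $d=5$ and $g\ge0$, or if $d=4$ and $g\ge6k$.
\end{lemma}

\begin{proof}
Applying $\ff$ reduces us to $g=0$ and $g=6k$, respectively. For $d=5$, restrict to the $T$-fixed point $z=v^5$.

For $d=4$, put $m=4k+1$ and consider the curves
$$v^4+b(z)v+z^m=0,\qquad b\ne0,\quad\deg b\le3k,$$
completed by one smooth point over $\infty$. They form a family of irreducible Gorenstein covers of arithmetic genus $6k$. Suppose the resolvent cubic $u^3-4z^mu-b^2$ had a root in $\CC(z)$. With $z=\zeta^4$, the pair $(u\zeta^{-2m},b\zeta^{-3m})$ would be a nonconstant map from $\P^1$ to the elliptic curve $Y^2=X^3-4X$. So there is no root, and the monodromy is primitive.

Give $z$ and $v$ weights $4$ and $m$. The family is then equivariant for a finite cover of $T$, which acts with positive weights on the $3k+1$ coefficients of $b$. Its base has equivariant Chow ring $\CC[t]/(t^{3k+1})$, in which $t^{2k}\ne0$.
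\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
(1) Choose $0\ne\rho\in K^i_g$ with $3i\le g$ and $i$ minimal. Each operator in Lemma \ref{lem:killed} lowers $i$ and preserves the inequality, so it kills $\rho$. Thus $\rho$ is a multiple of an even power of $t$, contrary to Lemma \ref{lem:t}.

(2) Write $U_r=K^r_{3r-1}$, and let $X,X'$ be the two operators of Lemma \ref{lem:ops} with $j=1$. They map $U_r$ to $U_{r-1}$. By (1), all other operators in Lemma \ref{lem:killed} kill $U_r$. So for $r\ge1$ the operators $X$ and $X'$ have no common kernel on $U_r$. They also commute there, since $t^{-1}[X,X']$ maps $U_r$ to $K^{r-3}_{3r-7}=0$.

We claim that $\dim U_1\le1$. We have $\dim A^1(\HH_{5,2})=1$ by \cite[Thm.~1.1]{CL3}, and $\BB_6^\iota$ has dimension $3$ in degree one. So $U_1+J^1$ has dimension $2$, with $J$ as in the proof of Proposition \ref{prop:present}. It suffices to show that $\pi_*\ee(1)\in J^1$ is not in $U_1$, where $1\in\BB_5$. Operators at $0$ commute with their conjugates under $\iota$, which act at $\infty$. Also $\pi_*\ff(1)=0$. So Proposition \ref{prop:sl2} gives
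$$
\pi_*\ff\,\pi_*\ee(1)=t^{-2}(1+\iota)[\ff,\ee](1)=\epsilon\,t^{-1}(h-h'-20t)=-25\epsilon\ne0 .
$$
As $\pi_*\ff$ kills $U_1$, the claim follows.

Since $\dim U_0\le1$, some nonzero combination $X''$ of $X$ and $X'$ kills $U_1$. If $X''$ kills $U_{r-1}$, then $X''U_r$ is killed by both $X$ and $X'$, and so vanishes. By induction $X''$ kills every $U_r$ with $r\ge1$. A complementary combination therefore embeds $U_r$ in $U_{r-1}$.
\end{proof}

\section{The Chow ring in higher codimension}\label{sec:high}

\subsection{The ring $R_{d,g}$}
Put $\bar R=\Q[\kappa_1,a]/(a^{d-3})$. If we set $w=c=a^{d-3}=0$ in \eqref{eq:subst}, every monomial in $t,x,y$ of degree at least $d-1$ vanishes. By Lemma \ref{lem:jets}, the ideal $I_d$ has no elements of smaller degree. So $\bar R$ is a quotient of $R_{d,g}$.

\begin{lemma}\label{lem:R}
The map $R_{d,g}\to\bar R$ is an isomorphism in degrees at least $2d-3$, and $R_{d,g}$ has the dimensions \eqref{eq:hilb}.
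\end{lemma}

\begin{proof}
Subtract a quadratic form in $x,t$ from $y$ to get $y'$ vanishing at the partitions of lengths $1$, $d-1$ and $d$. Write $y'=w'+\kappa't$. By Lemma \ref{lem:jets}, the ideal $I_d$ contains
$$
\Pi=\prod_{j=1}^d(x-jt),\qquad\Pi'y'\quad\text{with}\quad\Pi'=\prod_{j=2}^{d-2}(x-jt),
$$
and a monic quadratic in $y'$. Here $x-jt=a-(g-1+j)t$, with $g-1+j>0$. Filter $R_{d,g}$ by the polynomial degree $k$ in $w',\kappa'$. In the associated graded ring, the quadratic gives $w'\kappa'=w'^2+c\kappa'^2=0$.

The coefficients $\Pi_0,\Pi_1$ have degrees $d$ and $d-1$, and no common zero except the origin. So the Hilbert series of the piece $k=0$ is at most $\frac{(1-q^d)(1-q^{d-1})}{(1-q)(1-q^2)}$.

Identifying $\kappa',w'$ with $1,t$ presents the piece $k=1$ as a quotient of $\Q[a,t]/(\Pi',\Pi_1)$, shifted by one. These two polynomials are coprime, so its series is at most $q\frac{(1-q^{d-3})(1-q^{d-1})}{(1-q)^2}$.

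For $k\ge2$ the piece is generated over $\Q[a,c]$ by $\kappa'^k$. This element is killed by $\Pi'_0$ and $c\Pi_1'$, and by $c$ if $k\ge3$. So for $d=4$ the piece is spanned by $\kappa'^k$. For $d=5$ it is spanned by $\kappa'^k$, $a\kappa'^k$ and, if $k=2$, $c\kappa'^2$.

These bounds add up to \eqref{eq:hilb}, which proves the first claim. In each degree they are attained for $g\gg0$, by \cite[Thm.~1.1]{CL2} and Proposition \ref{prop:present}. The relations depend polynomially on $g$, so by semicontinuity the bounds are attained for all $g\ge2$.
\end{proof}

In $\bar R[t]/(t^2)$ we have $k_j=0$ for $j\ge d-1$, so $\kappa_j=0$ in $\bar R$ for $j\ge d-2$. For $d=5$, write $k_3$ as $(b_0t+b_1x)y$ plus a cubic in $x,t$. Comparing the partitions $(4,1)$ and $(3,2)$ gives $b_0+2b_1=101/60$. Comparing $(3,1,1)$ and $(2,2,1)$ gives $b_0+3b_1=11/6$. Hence, over $\bar R$,
\begin{equation}\label{eq:kappa2}
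k_2=-\tfrac12\kappa_1t,\qquad k_3=\tfrac3{20}ak_2,\qquad\kappa_2=\tfrac3{20}a\kappa_1 .
\end{equation}

\subsection{Relations from the moduli space of curves}
Put
$$
H_0=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\Bigl(\frac{-q}{12}\Bigr)^i,\qquad H_1=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\,\frac{1+6i}{1-6i}\Bigl(\frac{-q}{12}\Bigr)^i,
$$
and write $\langle\sum b_jq^j\rangle=\sum b_j\kappa_j$. Let
$$
C=H_1/H_0=1+12q-360q^2+\cdots,\qquad\Omega=\exp\langle-\log H_0\rangle=\exp(5\kappa_1-180\kappa_2+\cdots).
$$
Subscripts will denote graded parts. We need the following cases of the Faber--Zagier relations \cite{PP} and of Pixton's relations \cite{PPZ}; the latter hold in the Chow ring by \cite{Jan}.

\begin{theorem}[Pandharipande--Pixton, Janda]\label{thm:FZ}
The following relations hold in the Chow ring, with all $\kappa$ classes taken from $\mathcal M_g$.
\begin{enumerate}
\item If $g=3r-1$ or $3r-3$, then $\Omega_r=0$ on $\mathcal M_g$.
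\item If $g=3r-2$, then $(\Omega\,C(\psi))_r=0$ on $\mathcal M_{g,1}$.
\item If $g=3r-3$, then $\bigl(\Omega\,(\langle C\rangle^2+\langle C^2\rangle)\bigr)_r=0$ on $\mathcal M_g$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let $r=\lfloor g/3\rfloor+1$. The hypothesis says that $r\ge2d-3$. By Lemma \ref{lem:R}, we may compute in $\bar R$ in degrees $r$ and higher.

Let $d=4$. Then $\Omega=\exp(5\kappa_1)$ in $\bar R$. For $g=3r-1$ or $3r-3$, Theorem \ref{thm:FZ}(1) gives $\kappa_1^r=0$. For $g=3r-2$, apply $\alpha_*$ to relation (2) and take the coefficient of $t^0$. This gives $4\Omega_r=0$, with the same conclusion.

Let $d=5$. By \eqref{eq:kappa2} we have $\Omega=(1-180\kappa_2)\exp(5\kappa_1)$. The classes $\omega=\Omega_r$ and $\eta=\kappa_2(5\kappa_1)^{r-2}/(r-2)!$ form a basis of $\bar R^r$, and
\begin{gather*}
5\kappa_1\Omega_{r-1}=r\omega+360\eta,\qquad25\kappa_1^2\Omega_{r-2}=r(r-1)\omega+360(2r-3)\eta,\\
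\kappa_2\Omega_{r-2}=\eta,\qquad5\kappa_1\kappa_2\Omega_{r-3}=(r-2)\eta,\qquad3(r-1)a\Omega_{r-1}=100\eta .
\end{gather*}

Suppose $g=3r-2$. Applying $\alpha_*$ to relation (2) as before gives $5\Omega_r+12a\Omega_{r-1}=0$. Multiplying (2) by $\psi$ and applying $\phi_*$ gives $(6r-6)\Omega_r+12\kappa_1\Omega_{r-1}-360\kappa_2\Omega_{r-2}=0$. In our basis these read
$$(r-1)\omega+80\eta=0,\qquad(7r-5)\omega+420\eta=0 .$$
Their determinant is $-20(7r+1)\ne0$, so $A^r(\HH_{5,g})=0$.

Suppose $g=3r-3$. Relation (1) says $\omega=0$. With $\kappa_0=6r-8$, we have
$$
\langle C\rangle^2+\langle C^2\rangle=(\kappa_0+1)(\kappa_0+24\kappa_1)+144\kappa_1^2-(720\kappa_0+576)\kappa_2-8640\kappa_1\kappa_2 .
$$
So modulo $\omega$, relation (3) is $\frac{6048}5(7r-8)\eta=0$, and again $A^r(\HH_{5,g})=0$. In both cases all higher degrees vanish too, since $\bar R$ is generated in degree one.

Finally, suppose $g=3r-1$. Then $\omega=0$ is the relation displayed in Theorem \ref{thm:B}. By Propositions \ref{prop:present} and \ref{prop:K}(2), there is no other relation in degree $r$. The products $a\omega$ and $\kappa_1\omega$ span $\bar R^{r+1}$, so all higher degrees vanish.
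\end{proof}

\section{Further directions}

\subsection{Degrees four and five}
Our presentation leaves out finitely many spaces: those with $g\le11$ in degree $4$ and $g\le17$ in degree $5$. Their Chow rings are tautological, but we have not determined the relations above codimension $g/3$. We have also not described the classes on $\HH_{4,g}$ supported on the factoring covers. By Theorem \ref{thm:A}, these classes and the tautological ones together span $A^*(\HH_{4,g})$.

\subsection{Higher degree}
The proofs depend on writing $BS_d$ as the open orbit in $[V/G]$, and they give no information for $d\ge6$. The ring $S$ of smooth jets makes sense in every degree. It would be interesting to know whether it always accounts for the tautological relations through codimension $g/3$.

\end{document}
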